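\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\B{{\mathcal B}}
\def\F{{\mathcal F}}
\def\T{{\mathcal T}}
\def\Crit{{\mathcal C}}
\def\1{{\mathbf 1}}
\def\d{{\partial}}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hyp}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Semiclassical dynamics in ergodic potentials]
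{Semiclassical dynamics in one-dimensional Schr\"odinger equations
with ergodic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the semiclassical limit of the one-dimensional
Schr\"odinger equation with a slowly varying external potential and an
arbitrary bounded, stationary ergodic, rapidly oscillating potential.
The role of the Bloch bands is taken by the intervals on which the
Lyapunov exponent vanishes identically. There Peierls substitution
holds, with the rotation number as crystal momentum and with Bragg
reflection at the end points. At all other energies the particle does
not move, even if the spectrum is absolutely continuous. For wave
packets, both this freezing and the period-averaged Bloch oscillations
persist up to times $\exp(o(\eps^{-1/2}))$. These statements need no
gap, smallness, smoothness, arithmetic or mixing condition on the
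medium.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General setting}
This paper is about the limit $\eps\to0$ in
\begin{equation}\label{eq:S}
 i\eps\d_t\psi^\eps=H^\eps\psi^\eps,\qquad
 \psi^\eps_{\mid t=0}=\psi_0^\eps,\qquad (t,x)\in\R\times\R,
\end{equation}
where
\[
 H^\eps=H_0^\eps+U(x),\qquad
 H_0^\eps=-\eps^2\d_x^2+V_\omega\Big(\frac x\eps\Big).
\]

\begin{hyp}\label{hyp}
$V_\omega(y)=\mathcal V(\theta_y\omega)$, where $(\theta_y)_{y\in\R}$
is a measurable, measure preserving, ergodic flow on a probability space
$(\Omega,\P)$, and $\mathcal V$ is real, bounded and measurable.
Moreover $U\in C^2(\R;\R)$, $U''$ is bounded, and the zeros of $U'$ are
isolated.
\end{hyp}

This assumption is in force throughout. It covers periodic, almost
periodic and bounded random media, and it allows a constant nonzero
force. The operator $H^\eps$ is essentially self-adjoint on
$C_c^\infty(\R)$.

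For periodic $V_\omega$, the limit is the semiclassical model of solid
state physics: the particle follows the flow of $E_m(k)+U(x)$, where
$E_m$ is a Bloch band function. This rule, Peierls substitution, has
been justified with Wigner measures \cite{Ge,GMMP} and with adiabatic
perturbation theory \cite{HST,PST}. Carles and Sparber \cite{CS}, whose
paper is our starting point, proved it for wave packets of width
$\sqrt\eps$ up to the Ehrenfest time $c\ln(1/\eps)$. Later work treats
corrections to the flow \cite{WLW}, band crossings \cite{WW,CFM},
magnetic perturbations without a global gap \cite{CHP}, and slowly
modulated crystals \cite{Me}. All these results rest on the
Bloch--Floquet decomposition of the fast operator.

Much less is known without a lattice. An approximate Bloch theory for
weak quasi-periodic potentials, without external force, is developed in
\cite{BDGS}. The effect of a force on quasicrystals has been studied in
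physics \cite{SS,SC}. Spurrier and Cooper \cite{SC} observe that more
and more gaps become relevant as the force decreases, and they obtain an
effective band structure only for forces in a certain window. To our
knowledge, the limit $\eps\to0$ in a fixed aperiodic medium of this
kind has not been determined before.

We determine it for every medium in Assumption~\ref{hyp}. One might
expect the bands to be replaced by the spectrum, or by its absolutely
continuous part. The correct set is in general smaller than both: it is
the \emph{interior} of the zero set of the Lyapunov exponent.

\subsection{Bands and the semiclassical flow}\label{sec:bands}
Let $H_0=-\d_y^2+V_\omega(y)$, and let $\T_\ell(y,z)$ be the transfer
matrix of $H_0u=zu$ from $y$ to $y+\ell$. The Lyapunov exponent is
\[
 L(z)=\inf_{\ell>0}\ell^{-1}\,\E\ln\|\T_\ell(0,z)\|.
\]
The integrated density of states $N$ is continuous, and
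$N(\lambda)\le C\langle\lambda\rangle^{1/2}$. For $z\notin\R$, let
$m_\pm(y,z)$ be the logarithmic derivative of the solution that is
square integrable at $\pm\infty$. The Green function $G_0$ of $H_0$
satisfies $G_0(y,y;z)=(m_--m_+)^{-1}$. We use the following results of
Johnson--Moser \cite{JM} and Kotani \cite{Ko}; see also
\cite{DS,CL,PF}.

\begin{itemize}
\item[(K1)] For $r>0$, $\E\RE m_+(0,\lambda+ir)=-L(\lambda+ir)$ and
\[
 \E\IM G_0(0,0;\lambda+ir)=\int\frac{r\,dN(s)}{(s-\lambda)^2+r^2}.
\]
For a.e.\ $\lambda$, $L(\lambda+ir)$ decreases to $L(\lambda)$ as
$r\downarrow0$.
\item[(K2)] For a.e.\ $\lambda$ with $L(\lambda)=0$, the limit
$m(y,\lambda)=m_+(y,\lambda+i0)$ exists almost surely,
$\kappa:=\IM m>0$, and $\E\kappa^{-1}<\infty$.
\item[(K3)] Suppose that $L=0$ a.e.\ on an open interval. Then, almost
surely, $m_+(y,\cdot)$ continues analytically across it from the upper
half-plane, with $\kappa>0$ on the interval. The continuation equals
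$m_-$ in the lower half-plane, and $L=0$ on the whole interval.
\end{itemize}

\begin{definition}
A \emph{band} is a maximal open interval on which $L=0$. Its finite end
points are its \emph{edges}. We write $\B$ for the union of the bands,
and $\F=\R\setminus\bigcup_B\overline B$ for the set of \emph{frozen}
energies, the union being over all bands $B$.
\end{definition}

By (K3), distinct bands have disjoint closures. At the energies in (K2)
and (K3), the equation $H_0u=\lambda u$ has the solutions
\begin{equation}\label{eq:bloch}
 \chi_\sigma(y,\lambda)=\kappa(y,\lambda)^{-1/2}
 \exp\Big(i\sigma\int_0^y\kappa(s,\lambda)\,ds\Big),\qquad\sigma=\pm,
\end{equation}
which we call Bloch waves. On $\B$ we have
$G_0(y,y';\lambda+i0)=\frac i2\chi_+(y,\lambda)\chi_-(y',\lambda)$ for
$y\ge y'$. By Weyl--Titchmarsh theory, the map
$\psi\mapsto(4\pi)^{-1/2}\langle\chi_\sigma(\cdot,\lambda),\psi\rangle$
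is therefore unitary from the range of $\1_\B(H_0)$ onto
$L^2(\B\times\{\pm\})$, and it diagonalizes $H_0$. Let $\Pi_\pm$ be the
orthogonal projections on the two components. We keep this notation
after rescaling to the variable $x=\eps y$.

The momentum space $P$ consists of two copies of $\R$, glued along
$\R\setminus\B$. Its points are written $(\lambda,\sigma)$, and the sign
matters only for $\lambda\in\B$. Over a closed band we use the
\emph{crystal momentum}
\[
 k=\sigma\pi N(\lambda),\qquad\text{and write }\lambda=\mathcal E(k).
\]
The values $k$ and $-k$ are identified at an edge, so a bounded band
gives a circle, which is its Brillouin zone. We shall see that the
speed $v=1/(\pi N')$ is smooth on $\B$ and that $0<v\le2\pi N$.

On the phase space $\R\times P$, the total energy is $E=\lambda+U(x)$.
We define a flow $\Phi_t$, which preserves $E$, as the identity over
$\F$ and by
\begin{equation}\label{eq:flow}
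 \dot q=\mathcal E'(k)=\sigma v(\lambda),\qquad\dot k=-U'(q)
\end{equation}
over the closed bands. Here we exclude the countable set of
\emph{critical energies}
\[
 \Crit=\{e+U(x)\ ;\ e\text{ is an edge},\ U'(x)=0\}.
\]
Near an edge, $k$ then solves the Lipschitz equation
$\dot k=-U'(U^{-1}(E-\mathcal E(k)))$. Hence, over each closed band,
$\Phi_t$ is well defined and continuous on $\{E\notin\Crit\}$. It is
global and maps bounded sets to bounded sets, since
$|\dot q|\le C\langle E-U(q)\rangle^{1/2}$. An orbit runs along a
component of $\{x\,;E-U(x)\in B\}$ and reverses direction at its end
points.

\subsection{Main results}
A \emph{state} is a unit vector $\psi$ of $L^2(\R;\ell^2)$, with density
operator $\gamma=\sum_n|\psi_n\rangle\langle\psi_n|$. This includes pure
and mixed states. Products such as $\bar uw$ denote the scalar product
in $\ell^2$. For $f\in C_0(P)$, set
\[
 \hat f=f(H_0^\eps)\1_{\R\setminus\B}(H_0^\eps)
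 +\sum_{\sigma}f(H_0^\eps,\sigma)\Pi_\sigma .
\]
A measure $\mu$ on $\R\times P$ is the \emph{Wigner measure} of states
$\psi^\eps$, along a sequence $\eps\to0$, if
\[
 \langle\psi^\eps,\phi\hat f\psi^\eps\rangle\longrightarrow
 \int\phi(x)f(\lambda,\sigma)\,d\mu,\qquad
 \phi\in C_0(\R),\ f\in C_0(P).
\]
Such a measure always exists along a subsequence
(Lemma~\ref{lem:wigner}). Its mass is at most one. If the mass is one,
then $|\psi^\eps|^2dx$ converges narrowly to the $x$-marginal of $\mu$.

\begin{theorem}\label{th:main}
There is a set $\Omega_0$ of probability one, independent of $U$, with
the following property. Let $\omega\in\Omega_0$, and let $\psi_0^\eps$
have the Wigner measure $\mu_0$. Pass to any subsequence along which the
solution of \eqref{eq:S} has a Wigner measure $\mu_t$ for every $t$.

{\rm(a)} For all $t$, $\mu_t=\mu_0$ on $\{\lambda\in\F\}$. The mass over
each closed band is independent of $t$.

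{\rm(b)} Suppose that $\mu_0(E\in\Crit)=0$. Then
\begin{equation}\label{eq:transport}
 \mu_t=(\Phi_t)_*\mu_0\qquad\text{for all }t\in\R
\end{equation}
in each of the following cases:
\begin{itemize}
\item[(i)] every edge is an end point of a gap in the spectrum of $H_0$,
and the data are arbitrary;
\item[(ii)] the medium is arbitrary, and $\gamma_0^\eps\le C\eps$, as for
a Fermi gas;
\item[(iii)] the medium is arbitrary, and
$\psi_0^\eps(x)=\eps^{-1/2}\psi_0(x/\eps)$ for some $\psi_0\in L^2(\R)$.
\end{itemize}
\end{theorem}

Condition (i) is also necessary if \eqref{eq:transport} is to hold for
all $U$ and all data; see Remark~\ref{rem:sharp}.

We now turn to wave packets. Let
$z_0=(q_0,\lambda_0,\sigma_0)\in\R\times P$ and $E_0=\lambda_0+U(q_0)$.
Unit vectors $\psi_0^\eps\in L^2(\R)$, depending measurably on $\omega$,
form a \emph{wave packet at $z_0$} if
\begin{equation}\label{eq:wp}
 \eps^{-1/2}\big(\|(x-q_0)\psi_0^\eps\|
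 +\|(H_0^\eps-\lambda_0)\psi_0^\eps\|\big)
\end{equation}
is bounded in probability as $\eps\to0$ and, in case $\lambda_0\in\B$,
$\|\Pi_{-\sigma_0}\psi_0^\eps\|\to0$ in probability. The basic example
is the normalization of
\begin{equation}\label{eq:example}
 \eps^{-1/4}u_0\Big(\frac{x-q_0}{\sqrt\eps}\Big)
 \chi_{\sigma_0}\Big(\frac x\eps,\lambda_0\Big),\qquad
 u_0\in\mathcal S(\R)\setminus\{0\}.
\end{equation}
For periodic media these are the data of \cite{CS}. They are wave
packets for every $\lambda_0\in\B$ and for almost every $\lambda_0$ with
$L(\lambda_0)=0$; see \S\ref{sec:example}.

\begin{theorem}\label{th:wp}
Let $\psi_0^\eps$ be a wave packet at $z_0$. Let $T_\eps\ge1$ satisfy
$\sqrt\eps\ln T_\eps\to0$. The following limits hold in probability, for
all $\delta,T>0$.

{\rm(a)} If $\lambda_0\in\F$, then
\[
 \sup_{|t|\le T_\eps}\int_{|x-q_0|>\delta}|\psi^\eps(t,x)|^2dx
 \longrightarrow0 .
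\]

{\rm(b)} If $\lambda_0\in\B$ and $E_0\notin\Crit$, let $q(t)$ be the
position of $\Phi_t(z_0)$. Then
\[
 \sup_{|t|\le T}\int_{|x-q(t)|>\delta}|\psi^\eps(t,x)|^2dx
 \longrightarrow0 .
\]

{\rm(c)} If in addition the orbit is bounded, with period $\tau$, then
for every bounded continuous $\phi$,
\[
 \sup_{|t|\le T_\eps}\Big|\int_t^{t+\tau}\!\!\int\phi(x)
 |\psi^\eps(s,x)|^2dx\,ds-\int_0^\tau\phi(q(s))\,ds\Big|
 \longrightarrow0 .
\]
\end{theorem}

The long time statements come from a tunnelling law with an exact
exponent.

\begin{theorem}\label{th:zener}
Let $U'\ne0$ on $[x_1,x_2]$, $E_0\in\R$ and $R>0$. Let
$0<\eta_\eps\le\sqrt\eps$ satisfy $\sqrt\eps\ln\eta_\eps\to0$. Then, in
probability and uniformly for $|E-E_0|\le R\sqrt\eps$,
\[
 \eps\ln\big\|\1_{x>x_2}(H^\eps-E\mp i\eta_\eps)^{-1}\1_{x<x_1}\big\|
 \longrightarrow-\int_{x_1}^{x_2}L(E_0-U(x))\,dx .
\]
\end{theorem}

In a periodic medium this integral is the Zener action, familiar from
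the complex WKB method \cite{Bu,FK}.

\begin{example}[Media with bands]
For a periodic potential, our bands are the interiors of the usual ones,
with touching bands merged, and (i) holds. Closed gaps are crossed
without reflection, in agreement with \cite{WW}. Condition (i) also
holds for quasi-periodic finite-gap potentials, so these obey the
semiclassical model although they have no lattice. If $U=-Fx$, a band
$(a,b)$ carries Bloch oscillations of extent $(b-a)/|F|$ and period
$2\pi(N(b)-N(a))/|F|$.
\end{example}

\begin{example}[Media without bands]
If $L$ vanishes on no interval, then $\mu_t=\mu_0$ for all data. This
applies to all non-deterministic random potentials \cite{Ko}, and
whenever the spectrum is nowhere dense. Small analytic quasi-periodic
potentials with Diophantine frequencies have purely absolutely
continuous spectrum, which is generically a Cantor set \cite{El}.
Without a force, their transport is ballistic \cite{Zh}. In the Cantor
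case, the packets \eqref{eq:example} are stopped in the limit by every
$U$ in Assumption~\ref{hyp}. That an open gap blocks the motion is in
line with classical adiabatic theory \cite{Ne}. Our results show that no
gap is needed.
\end{example}

\begin{remark}
The results are one-dimensional. Unlike \cite{CS}, we describe where the
wave function is concentrated, and we give neither its envelope nor a
rate of convergence. We do not know whether the time scale in
Theorem~\ref{th:wp} is optimal.
\end{remark}

The paper proceeds as follows. In Section~\ref{sec:red}, a Fourier
transform in time turns \eqref{eq:S} into an ordinary differential
equation in $x$. In Section~\ref{sec:transport} we show that, at fixed
total energy, the limiting current has bounded variation in $x$ and
vanishes almost everywhere on the set where $L>0$. It must then vanish
on the essential closure of that set, which is why only the interior of
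$\{L=0\}$ conducts. Section~\ref{sec:edges} treats the edges. In
Section~\ref{sec:zener} we show that the force itself produces a Wegner
estimate at scale $\sqrt\eps$, and we deduce Theorem~\ref{th:zener}.
Theorem~\ref{th:wp} is proved in Section~\ref{sec:wp}.

\section{Reduction to a stationary problem}\label{sec:red}

The set $\Omega_0$ consists of those $\omega$ for which (K3) holds for
every band, $H_0$ has its almost sure spectrum, no edge is an eigenvalue
of $H_0$, and Birkhoff's theorem holds for countably many stationary
functions that appear below. None of these functions depends on $U$.
Until the end of Section~\ref{sec:edges} we fix $\omega\in\Omega_0$.
Constants are uniform for $x$ and $E$ in compact sets.

\subsection{Estimates on Bloch waves}
Write $m=\rho+i\kappa$.

\begin{lemma}\label{lem:bloch}
Let $\Lambda\subset\B$ be compact. On $\Lambda$, the functions $m$,
$\kappa^{-1}$ and all their $\lambda$-derivatives are bounded uniformly
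in $y$ and $\omega$. We have
\begin{equation}\label{eq:N}
 \pi N=\E\kappa,\qquad 2/v=\E\kappa^{-1},\qquad 0<v\le2\pi N .
\end{equation}
If $b$ is smooth and supported in $\Lambda$, and $n\in\{\pm1,\pm2\}$,
then
\begin{equation}\label{eq:nsp}
 \Big|\int b(\lambda)\exp\Big(in\int_{y'}^y\kappa(s,\lambda)\,ds\Big)
 d\lambda\Big|\le C\|b\|_{C^4}\langle y-y'\rangle^{-4}.
\end{equation}
\end{lemma}

\begin{proof}
Since $V_\omega$ is bounded, $m_+(y,i)$ stays in a fixed compact subset
of the upper half-plane. By (K3), $m(y,\cdot)$ is holomorphic with
positive imaginary part on $(\C\setminus\R)\cup\B$. The bounds follow
from the inequalities of Harnack and Cauchy.

The Riccati equation $\d_ym=V_\omega-\lambda-m^2$ gives
$\d_y\kappa=-2\rho\kappa$. Differentiating its real part in $\lambda$,
we find
\begin{equation}\label{eq:twist}
 \d_\lambda\kappa=\frac1{2\kappa}
 +\d_y\Big(\frac{\d_\lambda\rho}{2\kappa}\Big).
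\end{equation}
Counting the zeros of the real solution $\IM\chi_+$ gives
$\pi N=\E\kappa$. The rest of \eqref{eq:N} follows from \eqref{eq:twist}
and Jensen's inequality. Also by \eqref{eq:twist}, the
$\lambda$-derivative of $\int_{y'}^y\kappa$ has modulus at least
$c|y-y'|-C$. Its higher derivatives are $O(|y-y'|)$, so four
integrations by parts yield \eqref{eq:nsp}.
\end{proof}

For $g\in C_c^\infty(\B)$, the operator $\Pi_\sigma g(H_0)$ has the
kernel
\[
 K_\sigma(y,y')=\frac1{4\pi}\int g(\lambda)\chi_\sigma(y,\lambda)
 \overline{\chi_\sigma(y',\lambda)}\,d\lambda .
\]
By \eqref{eq:nsp} and the unitarity of the expansion in Bloch waves,
\begin{equation}\label{eq:kernel}
\begin{gathered}
 |K_\sigma(y,y')|\le C\langle y-y'\rangle^{-4},\\
 \int K_\sigma(y,y')\chi_{\sigma'}(y',\lambda)\,dy'
 =\delta_{\sigma\sigma'}\,g(\lambda)\chi_\sigma(y,\lambda).
\end{gathered}
\end{equation}
The identity holds for a.e.\ $\lambda\in\B$, hence for all
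$\lambda\in\B$ by continuity.

\subsection{Wigner measures}

\begin{lemma}\label{lem:wigner}
Every sequence of solutions of \eqref{eq:S} has a subsequence with
Wigner measures $\mu_t$ for all $t$. The convergence is locally uniform
in $t$, and $t\mapsto\mu_t$ is vaguely continuous.
\end{lemma}

\begin{proof}
The functions $(\lambda-z)^{-1}$ with $z\notin\R$, and
$g(\lambda)\1_{\sigma=\pm}$ with $g\in C_c^\infty(\B)$, span a dense
subspace of $C_0(P)$. For $f$ in this span and $\phi\in C_c^2$, we have
$[\phi,\hat f]=O(\eps)$, by the resolvent identity and by
\eqref{eq:kernel}. So, modulo families whose norm tends to zero, the
$*$-homomorphisms $\phi\mapsto\phi$ and $f\mapsto\hat f$ commute. They
define a $*$-homomorphism on $C_0(\R\times P)$, and hence subsequential
limits of expectation values are given by positive measures.

Next, $\hat f$ commutes with $H_0^\eps$, and $\eps\d_x\hat f$ and
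$\hat f\eps\d_x$ are bounded. On $\supp\phi$ we may replace $U$ by a
function in $C_c^2$. Thus $[H^\eps,\phi\hat f\phi]=O(\eps)$, and the
expectation of $\phi\hat f\phi$ is uniformly Lipschitz in $t$. The
Arzel\`a--Ascoli theorem concludes the proof.
\end{proof}

\begin{lemma}\label{lem:energy}
Let $\phi\in C_c^\infty(\R)$, $g\in C_0(\R)$ and $\delta>0$. There is $C$
such that, for all $E\in\R$ and $w\in D(H^\eps)$,
\[
 \|(g(H_0^\eps)-g(E-U))\phi w\|
 \le(\delta+C\eps)\|w\|+C\|(H^\eps-E)w\| .
\]
\end{lemma}

\begin{proof}
By density, we may take $g(\lambda)=(\lambda-z)^{-1}$. The function
$b=\phi\,(E-U-z)^{-1}$ is bounded in $C^2$ uniformly in $E$, and
\[
 (H_0^\eps-z)bw=\phi w+b(H^\eps-E)w+[H_0^\eps,b]w .
\]
Apply $(H_0^\eps-z)^{-1}$, and use
$(H_0^\eps-z)^{-1}[H_0^\eps,b]=O(\eps)$.
\end{proof}

\subsection{The equation at fixed energy}\label{sec:ode}
Consider $u\in D(H^\eps)$ and $\tilde u\in L^2$ with
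\begin{equation}\label{eq:quasi}
 (H^\eps-E)u=-i\eps\tilde u,\qquad\text{and set }
 n=\|u\|^2+\|\tilde u\|^2 .
\end{equation}
From now on $\lambda=E-U(x)$, and functions of $(y,\lambda)$ are
evaluated at $(x/\eps,E-U(x))$. The vector $\Psi=(u,\eps\d_xu)$ solves
\begin{equation}\label{eq:system}
 \d_x\Psi=\frac1\eps Z\Psi+\begin{pmatrix}0\\i\tilde u\end{pmatrix},
 \qquad Z=\begin{pmatrix}0&1\\V_\omega-\lambda&0\end{pmatrix}.
\end{equation}
Testing \eqref{eq:quasi} against $\phi^2u$, with $\phi\in C_c^\infty$,
gives
\begin{equation}\label{eq:ell}
 \|\phi\Psi\|\le C\|u\|_{L^2(\supp\phi)}+C\eps\|\tilde u\| .
\end{equation}
We call a function $F$ \emph{slow} on a compact interval $I$ if
$\|F\|_{W^{1,1}(I)}\le Cn$. Then also $\sup_I|F|\le Cn$. The current is
slow, since
\begin{equation}\label{eq:J}
 J:=2\IM(\bar u\,\eps\d_xu)\quad\text{satisfies}\quad
 \d_xJ=2\RE(\bar u\tilde u).
\end{equation}

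Where $\lambda\in\B$, we use a version of generalized Pr\"ufer variables
(cf.\ \cite{KRS}). Define $a_\pm$ by
\[
 u=\kappa^{-1/2}(a_++a_-),\qquad
 \eps\d_xu=\kappa^{-1/2}(ma_++\bar ma_-).
\]
Then $J=2|a_+|^2-2|a_-|^2$. Differentiating
$a_+=(\eps\d_xu-\bar mu)/(2i\sqrt\kappa)$ and
$a_-=(mu-\eps\d_xu)/(2i\sqrt\kappa)$, and using the Riccati equation, we
obtain
\begin{equation}\label{eq:a}
 \d_xa_\sigma=i\sigma\Big(\frac\kappa\eps
 -\frac{U'\d_\lambda\rho}{2\kappa}\Big)a_\sigma
 +U'c_\sigma a_{-\sigma}+\frac{\sigma\tilde u}{2\sqrt\kappa},\qquad
 c_+=\bar c_-=\frac{\d_\lambda\bar m}{2i\kappa}.
\end{equation}
In particular,
\begin{equation}\label{eq:a2}
 \d_x|a_\sigma|^2=2U'\RE(c_+\bar a_+a_-)
 +\sigma\kappa^{-1/2}\RE(\bar a_\sigma\tilde u).
\end{equation}
So $|a_\pm|^2$ are slow as long as $\lambda$ stays in a compact subset
of $\B$.

We apply this to a solution of \eqref{eq:S}. For a real
$\zeta\in C_c^\infty(\R)$, set
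\[
 u_\zeta(E,x)=(2\pi\eps)^{-1/2}\int\zeta(t)e^{iEt/\eps}\psi^\eps(t,x)\,dt,
 \qquad u=u_\zeta,\quad\tilde u=u_{\zeta'} .
\]
Then \eqref{eq:quasi} holds for each $E$, and
$\int n(E)\,dE=\|\zeta\|_{H^1}^2$ by Plancherel's theorem. Define
\[
 M=\int\zeta^2\mu_t\,dt,\qquad\widetilde M=\int(\zeta^2)'\mu_t\,dt .
\]
We use the same letters for their images in the $(x,E)$-plane. We write
$M^\sigma$ and $\widetilde M^\sigma$ for their parts with $\lambda\in\B$
and sign $\sigma$. The symbol $\rightharpoonup$ denotes vague
convergence of measures in $(x,E)$.

\begin{lemma}\label{lem:ident}
We have $|u|^2\rightharpoonup M$ and
$2\RE(\bar u\tilde u)\rightharpoonup\widetilde M$. On
$\{\lambda\in\B\}$,
\[
 \kappa^{-1}|a_\sigma|^2\rightharpoonup M^\sigma,\qquad
 2\kappa^{-1/2}\RE(\bar a_\sigma\tilde u)
 \rightharpoonup\widetilde M^\sigma .
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:energy} shows that
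$(g(H_0^\eps)-g(E-U))\phi u\to0$ in $L^2(dx\,dE)$. The same holds for
$\tilde u$, which solves \eqref{eq:quasi} with source $u_{\zeta''}$.
Plancherel's theorem in $t$ now gives the first two limits. The other
two follow in the same way once we know that, for $g\in C_c^\infty(\B)$,
\begin{equation}\label{eq:dir}
 \Pi_\sigma g(H_0^\eps)\phi u-g(E-U)\phi\,\kappa^{-1/2}a_\sigma
 \longrightarrow0\quad\text{in }L^2(dx\,dE).
\end{equation}

Take $g_1\in C_c^\infty(\B)$ equal to one on $\supp g$. By
Lemma~\ref{lem:energy}, we may replace $\phi u$ in the first term by
$g_1(E-U)\phi u=w_++w_-$, where
$w_\pm=g_1(E-U)\phi\,\kappa^{-1/2}a_\pm$. Fix $\ell$ and put
$y=x/\eps$. Integrating \eqref{eq:a} over a length $\eps|s|$ with
$|s|\le\ell$, we find
\[
 w_\pm(x+\eps s)=w_\pm(x)\,
 \frac{\chi_\pm(y+s,E-U(x))}{\chi_\pm(y,E-U(x))},
\]
up to an error of norm at most $C_\ell\,\eps\,n^{1/2}$ in $L^2(dx)$.
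Insert this in $\int K_\sigma(y,y+s)w_\pm(x+\eps s)\,ds$. By
\eqref{eq:kernel}, the result is $\delta_{\sigma\pm}\,g(E-U)w_\pm$, up to
an error of norm at most $(C_\ell\,\eps+C\ell^{-3})n^{1/2}$. Letting
$\eps\to0$ and then $\ell\to\infty$ proves \eqref{eq:dir}.
\end{proof}

\subsection{Averaging}

\begin{lemma}\label{lem:avg}
Let $c(y,\lambda)$ be stationary in $y$, bounded, and Lipschitz in
$\lambda$ on a compact interval $\Lambda$, uniformly in $y$ and
$\omega$. Outside a null set that is independent of $U$, the following
holds. If $I,K$ are compact intervals with $K-U(I)\subset\Lambda$, then
\[
 \sup_{E\in K}\Big|\int_I(c-\E c)\,F\,dx\Big|
 \le o(1)\,\|F\|_{W^{1,1}(I)}\qquad(\eps\to0),
\]
uniformly in $F$.
\end{lemma}

\begin{proof}
Apply Birkhoff's theorem for $\lambda$ in a countable dense set. Cut $I$
and $K$ into short intervals, on which $E-U(x)$ is almost constant. This
shows that the primitive in $x$ of $c-\E c$ tends to zero uniformly on
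$I\times K$. Now integrate by parts.
\end{proof}

\section{Derivation of the transport equation}\label{sec:transport}

Fix $\zeta$. After a further extraction, $J\rightharpoonup j$. By
\eqref{eq:J} and Lemma~\ref{lem:ident},
\begin{equation}\label{eq:cont}
 \d_xj=\widetilde M .
\end{equation}

\subsection{The current where $L$ is positive}
The next argument compares current and transfer matrices, in the spirit
of \cite{LS}.

\begin{proposition}\label{prop:zero}
The measure $j$ vanishes on $\{(x,E)\,;L(E-U(x))>0\}$.
\end{proposition}

\begin{proof}
For $\T\in SL(2,\R)$ we have
\[
 |J|\,\|\T\|\le2|\Psi|\,|\T\Psi| .
\]
Indeed, $J$ and the norms are invariant under rotations, so we may
assume that $\T$ is diagonal, and then this is the Cauchy--Schwarz
inequality.

Let $I\times K$ be a compact rectangle and fix $\ell\in\mathbb N$. By
Duhamel's formula for \eqref{eq:system}, the difference between
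$\T_\ell\Psi(x)$ and $\Psi(x+\eps\ell)$ has norm at most
$C_\ell\,\eps\,n^{1/2}$ in $L^2(I)$. With \eqref{eq:ell}, this gives
\[
 \iint_{I\times K}\|\T_\ell\|\,|J|\,dx\,dE\le C+C_\ell\,\eps,
\]
where $C$ does not depend on $\ell$. Since $|J|$ is slow,
Lemma~\ref{lem:avg} lets us replace $\|\T_\ell\|$ by its expectation.
This is a continuous function of $\lambda$, and it is at least
$e^{\ell L(\lambda)}$ by Jensen's inequality. Therefore
$\int e^{\ell L(E-U(x))}d|j|\le C$, the integral being over the interior
of $I\times K$. Let $\ell\to\infty$.
\end{proof}

\subsection{The current in a band}

\begin{proposition}\label{prop:band}
On $\{\lambda\in\B\}$ we have $2|a_\sigma|^2\rightharpoonup vM^\sigma$,
and
\[
 j=vM^+-vM^-,\qquad\sigma\,\d_x(vM^\sigma)=\widetilde M^\sigma .
\]
\end{proposition}

\begin{proof}
Since $|a_\sigma|^2$ is slow and $\E\kappa^{-1}=2/v$, the first two
claims follow from Lemmas~\ref{lem:ident} and~\ref{lem:avg}. In view of
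\eqref{eq:a2}, it remains to show that
$U'c_+w\rightharpoonup0$, where $w=\bar a_+a_-$.

Let $b(x,E)$ be a smooth test function supported inside a rectangle
$I\times K$, with $K-U(I)$ in a compact interval $\Lambda\subset\B$. By
\eqref{eq:a},
\[
 \sup_I|w|+\|\d_xw+2i\eps^{-1}\kappa w\|_{L^1(I)}\le Cn .
\]
In $\int bU'c_+w\,dx$, shift $x$ by $\eps s$ and average over
$s\in[0,\ell]$. We obtain
\[
 \int bU'c_+w\,dx=\int bU'\,\Gamma_\ell\,w\,dx+O(C_\ell\,\eps n),
\]
with the stationary function
\[
 \Gamma_\ell(y,\lambda)=\frac1\ell\int_0^\ell c_+(y+s,\lambda)
 \exp\Big(-2i\int_y^{y+s}\kappa(s',\lambda)\,ds'\Big)ds .
\]
The main term is at most $Cn\int_I|U'||\Gamma_\ell|\,dx$. We apply
Lemma~\ref{lem:avg} to $|\Gamma_\ell|$. Since $U$ is piecewise monotone,
we can then change variables, and we get
\[
 \limsup_{\eps\to0}\Big|\iint bU'c_+w\,dx\,dE\Big|
 \le C\int_\Lambda\E|\Gamma_\ell(0,\lambda)|\,d\lambda .
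\]
Finally, insert a smooth cutoff in $\lambda$, expand the square, and use
\eqref{eq:nsp}:
\[
 \int_\Lambda|\Gamma_\ell(0,\lambda)|^2d\lambda
 \le\frac C{\ell^2}\int_0^\ell\!\!\int_0^\ell
 \langle s-s'\rangle^{-4}ds\,ds'\le\frac C\ell .
\]
Let $\ell\to\infty$.
\end{proof}

\subsection{Frozen energies}\label{sec:frozen}
Fix $E$ and $x_0$. We say that a side of $x_0$ is \emph{blocked} if the
set $\{x\,;L(E-U(x))>0\}$ has positive measure in every neighborhood of
$x_0$ on that side. If a side is not blocked, then $E-U$ maps a small
open interval on that side diffeomorphically onto an interval where
$L=0$ a.e., hence into a band. It follows that:
\begin{itemize}
\item both sides of $x_0$ are blocked if $E-U(x_0)\in\F$;
\item if $E-U(x_0)$ is an edge of $B$, then any side on which $E-U$
leaves $\overline B$ is blocked.
\end{itemize}

Disintegrate $j$, $M$ and $\widetilde M$ with respect to a common
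measure $\nu(dE)$. By \eqref{eq:cont} and Propositions~\ref{prop:zero}
and~\ref{prop:band}, the following holds for $\nu$-a.e.\ $E$.

\begin{itemize}
\item[(F1)] $j_E$ is a function of locally bounded variation, with
$\d_xj_E=\widetilde M_E$. Its one-sided limit on any blocked side is
zero.
\item[(F2)] On $\{x\,;E-U(x)\in\B\}$ we have
$vM_E^\sigma=j_E^\sigma\,dx$, where $j_E=j_E^+-j_E^-$ and
$\sigma\d_xj_E^\sigma=\widetilde M_E^\sigma$.
\end{itemize}

Let $\mu_t^B$ be the restriction of $\mu_t$ to
$\{\lambda\in\overline B\}$. The next proposition contains
Theorem~\ref{th:main}(a).

\begin{proposition}\label{prop:frozen}
The restriction of $\mu_t$ to $\{\lambda\in\F\}$ is independent of $t$.
For each band $B$, the map $t\mapsto\mu_t^B$ is vaguely continuous, and
the distribution of $E$ under $\mu_t^B$ is independent of $t$.
\end{proposition}

\begin{proof}
At each $x$ with $E-U(x)\in\F$, both one-sided limits of $j_E$ are zero.
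The derivative of a BV function vanishes on such a set of points: it has
no atoms there, and its diffuse part vanishes on level sets
\cite[Proposition~3.92]{AFP}. So $\widetilde M=0$ on $\{\lambda\in\F\}$.
Every real test function in $t$ is a difference of two squares
$\zeta^2$. Hence the restriction of $\mu_t$ to this set equals a fixed
measure $\mu^\F$ for a.e.\ $t$.

The set $X_E=\{x\,;E-U(x)\in\overline B\}$ is a locally finite union of
disjoint closed intervals, some of which may be points. Their outer
sides are blocked. Thus
$\d_x(\1_{X_E}j_E)=\1_{X_E}\widetilde M_E$. With (F2), this gives
\begin{equation}\label{eq:mass}
 \frac d{dt}\int\phi(x)g(E)\,d\mu_t^B
 =\int_{\lambda\in B}\sigma v(\lambda)\phi'(x)g(E)\,d\mu_t
\end{equation}
in the sense of distributions, for $\phi,g\in C_c^1$. Take
$\phi=\phi_0(x/R)$ with $\phi_0=1$ near zero. As
$v\le C\langle x\rangle$ when $E$ is bounded, the right hand side tends
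to zero boundedly as $R\to\infty$. So the distribution of $E$ under
$\mu_t^B$ equals a fixed measure $\nu^B$ for a.e.\ $t$, and
$\sum_B\nu^B(\R)\le1$.

Let $\mathcal I$ be the set of times, of full measure, at which all
these identities hold. Let $t_0$ be arbitrary, and let
$\mathcal I\ni t_n\to t_0$. Along a subsequence, each $\mu_{t_n}^B$
converges vaguely to a measure $\mu^B_*$ carried by the closed set
$\{\lambda\in\overline B\}$. The masses are dominated by the summable
sequence $\nu^B(\R)$. Hence
$\mu_{t_0}=\mu^\F+\sum_B\mu_*^B$. This shows that $\mu_{t_0}=\mu^\F$
over $\F$ and that $\mu_*^B=\mu_{t_0}^B$. Since $t_0$ and $t_n$ were
arbitrary, $\mu_t^B$ is continuous. We can now integrate
\eqref{eq:mass} between any two times, and let $R\to\infty$ again.
\end{proof}

\section{Reflection at the band edges}\label{sec:edges}

\subsection{A criterion}

\begin{proposition}\label{prop:reflect}
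Let $B$ be a band with $\mu_0^B(E\in\Crit)=0$. Suppose that, for a.e.\
$t$, the measure $\mu_t$ gives no mass to
$\{\lambda\in\d B,\ U'(x)\ne0\}$. Then $\mu_t^B=(\Phi_t)_*\mu_0^B$ for
all $t$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:frozen}, all the $\mu_t^B$ are carried by
$\{E\notin\Crit\}$. So $M$ and $\widetilde M$ give no mass to
$\{\lambda\in\d B\}$.

Consider an orbit of energy $E\notin\Crit$, where (F1) and (F2) hold.
Parametrize it by time $s$, so that $ds=|dx|/v$. By (F2), $M_E$ has the
density $j_E^\sigma$ with respect to $ds$, and
$\d_sM_E=\widetilde M_E$ away from the turning points. At a turning
point, $j_E$ has no jump, because $\widetilde M_E$ has no atom there.
Its limit from outside is zero by (F1). So $j_E^+$ and $j_E^-$ have the
same limit, and $\d_sM_E=\widetilde M_E$ holds on the whole orbit.

Integrating in $E$ and varying $\zeta$, we get
\[
 \frac d{dt}\int h\,d\mu_t^B=\int\d_sh\,d\mu_t^B
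\]
in the sense of distributions. Here $h$ is any bounded Borel function
with bounded support which is $C^1$ along orbits, with bounded
derivative. Take $h=\int\beta(r)\,a\circ\Phi_r\,dr$, with
$a\in C_c(\R\times P)$ and $\beta\in C_c^\infty(\R)$. This shows that
\[
 F(t,r)=\int a\circ\Phi_r\,d\mu_t^B
\]
solves $\d_tF=\d_rF$. The function $F$ is continuous, since $\mu_t^B$ is
continuous in $t$ and the flow is continuous on a set that carries all
these measures. Therefore $F(t,0)=F(0,t)$.
\end{proof}

To prove Theorem~\ref{th:main}(b), it remains to show in each of the
three cases that no mass sits at an edge during a set of times of
positive measure.

\subsection{Edges next to a gap}
Case (i) follows from the next lemma.

\begin{lemma}\label{lem:gap}
If the edge $e$ is an end point of a spectral gap, then $M$ gives no
mass to $\{\lambda=e,\ U'(x)\ne0\}$.
\end{lemma}

\begin{proof}
We assume that the gap lies to the right of $e$. In the other case,
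replace $\sqrt{z-e}$ below by $\sqrt{e-z}$.

\emph{Step 1: a conserved quadratic form.} Let
\[
 W(y,z)=\frac1{m_--m_+}
 \begin{pmatrix}m_+m_-&-\frac12(m_++m_-)\\
 -\frac12(m_++m_-)&1\end{pmatrix}.
\]
Up to a fixed rotation, this is the Weyl matrix of $H_0$ at $y$. It is a
Herglotz function, analytic and real in the gap. For bounded $z$ it
satisfies $\|W\|\le C/|\IM z|$, uniformly in $y$. We have
$\det W=-1/4$, and the constancy of Wronskians gives
$\d_yW+WZ+Z^TW=0$. On the band, $W(y,\lambda+i0)$ is purely imaginary,
and
\[
 \langle\Psi,W\Psi\rangle=i(|a_+|^2+|a_-|^2).
\]
Thus $S=\sqrt{z-e}\,W$ has real boundary values on both sides of $e$. By
reflection it is holomorphic in a punctured disc around $e$, where
$\|S\|\le C|z-e|^{1/2}/|\IM z|$. The submean inequality for
$\|S\|^{1/2}$ on discs of radius $|z-e|/2$ improves this to
$\|S\|\le C|z-e|^{-1/2}$. So the singularity is removable, and $S$ and
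its $z$-derivatives are bounded near $e$, uniformly in $y$.

\emph{Step 2: a sign.} For real $\lambda$ near $e$, the matrix $S$ is
real and symmetric. Put $S^\#=\Tr S-S$. Then
\begin{equation}\label{eq:CH}
 S^\#S=\det S=-\tfrac14(\lambda-e),\qquad
 (\d_\lambda S^\#)S+S^\#\d_\lambda S=-\tfrac14 .
\end{equation}
At $\lambda=e$, the second identity gives $\|S\|\ge c>0$, and then the
first gives $|\Tr S|\ge c$. By continuity, $\Tr S$ has a fixed sign and
is bounded away from zero, for all $y$ and all $\lambda$ near $e$. Set
$Q=\langle\Psi,S\Psi\rangle$. From \eqref{eq:CH} and \eqref{eq:system},
\begin{gather*}
 (\Tr S)\langle\Psi,\d_\lambda S\,\Psi\rangle
 =-\tfrac14|\Psi|^2+O(|S\Psi||\Psi|),\\
 |S\Psi|^2\le C|Q|+C|\lambda-e||\Psi|^2,\\
 \d_xQ=-U'\langle\Psi,\d_\lambda S\,\Psi\rangle+O(|S\Psi||\tilde u|).
\end{gather*}

Let $U'(x_0)\ne0$. Choose a small interval $I$ centered at $x_0$, and
then a much smaller interval $K$ centered at $e+U(x_0)$. For $E\in K$,
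the turning point lies in the middle third of $I$, and $Q$ is slow on
$I$. With a fixed sign, we have on $I\times K$
\begin{equation}\label{eq:pos}
 c|\Psi|^2\le\pm\d_xQ+C|S\Psi|(|\Psi|+|\tilde u|).
\end{equation}

\emph{Step 3: integration.} Let $\beta\in C_c^\infty(-1,1)$ be
nonnegative and equal to one near zero. Multiply \eqref{eq:pos} by
$\beta((\lambda-e)/\delta)$ and integrate over $I\times K$. For each
$E$, this cutoff restricts $x$ to an interval of length $O(\delta)$, on
which $\int|S\Psi|^2dx\le C\delta n$. Hence
\[
 \iint\beta\Big(\frac{\lambda-e}\delta\Big)|u|^2
 \le C\sqrt\delta+\frac C\delta
 \iint\Big|\beta'\Big(\frac{\lambda-e}\delta\Big)\Big|\,|Q| .
\]
Let $\eps\to0$. On the gap side, $u\to0$ in $L^2_{\rm loc}(dx\,dE)$,
because $\hat f=0$ when $f$ is supported in the gap. By \eqref{eq:ell},
$Q\to0$ in $L^1_{\rm loc}$ there. On the band side,
$|Q|=\sqrt{e-\lambda}\,(|a_+|^2+|a_-|^2)$. By (F2), on the part of $I$
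where $\lambda<e$,
\[
 \sup j_E^\sigma\le C\big(M_E(I)+|\widetilde M^\sigma_E|(I)\big),
\]
and the right hand side is $\nu$-integrable on $K$. So the band side
contributes $O(\sqrt\delta)$. Thus the mass that $M$ gives to
$\{\lambda=e\}$ near $x_0$ is $O(\sqrt\delta)$, for every small
$\delta$.
\end{proof}

\subsection{Fermi gases and microscopic data}
In case (ii), $\gamma^\eps(t)\le C\eps$ for all $t$. Let
$g(\lambda)=\IM(\lambda-e-ir)^{-1}$, where $e$ is an edge and $r>0$ is
rational. By Birkhoff's theorem and (K1),
\[
 \eps\Tr\big(\phi g(H_0^\eps)\phi\big)
 =\int\phi^2\IM G_0\Big(\frac x\eps,\frac x\eps;e+ir\Big)dx
 \longrightarrow\int\phi^2dx\int g\,dN .
\]
Therefore
\begin{equation}\label{eq:pauli}
 \int_{\lambda=e}\phi^2d\mu_t
 \le C\int\frac{r^2\,dN(s)}{(s-e)^2+r^2}\longrightarrow0
 \qquad(r\to0),
\end{equation}
since $N$ is continuous. This settles case (ii).

For pure states, averaging in time gives a substitute for the bound
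$\gamma^\eps\le C\eps$. The second half of the following proof is a
standard device in quantum dynamics; cf.\ \cite{La}.

\begin{lemma}\label{lem:time}
Let $I_0,K$ be compact intervals with $K-U(I_0)\subset\B$. Let
$f\in L^2(\R)$ be supported in $I_0$, let $0\le g\le\1_K$, and set
$\psi(t)=e^{-itH^\eps/\eps}g(H^\eps)f$. Then, for every $t_0$,
\[
 \int_{t_0}^{t_0+1}|\psi(t)\rangle\langle\psi(t)|\,dt
 \le C\|f\|_{L^1}^2\;g^2(H^\eps),
\]
where $C$ is independent of $\eps$, $t_0$, $f$ and $g$.
\end{lemma}

\begin{proof}
Cut $K$ into consecutive intervals $K_l$ of length $\eps$, the last one
possibly shorter. The function $u=\1_{K_l}(H^\eps)f$ solves
\eqref{eq:quasi} for $E\in K_l$, with $\|\tilde u\|\le\|u\|$. Since
$|a_\pm|^2$ are slow, $\sup_{I_0}|u|\le C\|u\|$. Thus
$\|u\|^2=\langle f,u\rangle\le C\|f\|_{L^1}\|u\|$, that is,
$\|u\|\le C\|f\|_{L^1}$.

For $\varphi\in L^2$, write
$\langle\varphi,\psi(t)\rangle=\int e^{-itE/\eps}d\xi(E)$ by the
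spectral theorem. Then
$|\xi|(K_l)\le C\|f\|_{L^1}\|(g\1_{K_l})(H^\eps)\varphi\|$. Majorizing
$\1_{[t_0,t_0+1]}$ by a Gaussian, we obtain
\[
 \int_{t_0}^{t_0+1}|\langle\varphi,\psi(t)\rangle|^2dt
 \le C\iint e^{-(E-E')^2/\eps^2}d|\xi|(E)\,d|\xi|(E')
 \le C\sum_l|\xi|(K_l)^2 .
\]
The last sum is at most $C\|f\|_{L^1}^2\|g(H^\eps)\varphi\|^2$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{th:main}]
Consider case (iii), and fix a band $B$. Its edges are not eigenvalues
of $H_0$, so we can write
\[
 \psi_0=\1_{\R\setminus\overline B}(H_0)\psi_0+g(H_0)f+\psi_3 ,
\]
with $g\in C_c^\infty(B;[0,1])$, $f\in C_c(\R)$, and $\|\psi_3\|$ as
small as we like. After extraction, $\mu_t$ is at most three times the
sum of the Wigner measures of the three corresponding solutions. By part
(a), the first of these has no mass over $\overline B$. The third has
mass at most $\|\psi_3\|^2$.

As for the second, $H_0+U(\eps y)\to H_0+U(0)$ in the strong resolvent
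sense. So we may replace its initial value by $g(H^\eps-U(0))f^\eps$,
where $f^\eps=\eps^{-1/2}f(\cdot/\eps)$. Now
$\|f^\eps\|_{L^1}^2=O(\eps)$, and Lemma~\ref{lem:time} shows that the
density operator averaged over a unit time interval is at most $C\eps$.
By the argument leading to \eqref{eq:pauli}, its Wigner measure has no
mass at the edges. Letting $\|\psi_3\|\to0$, we see that
Proposition~\ref{prop:reflect} applies.
\end{proof}

\begin{remark}\label{rem:sharp}
Suppose that an edge $e$ of $B$ is not an end point of a gap, and take
$U=-x$. Then the spectrum accumulates at $e$ from outside
$\overline B$. Choose unit vectors $\psi_n$ whose spectral supports
avoid $\overline B$ and shrink to $e$. The other bands that meet these
supports also shrink to $e$, because closed bands are disjoint. By case
(iii), the Wigner measures of the corresponding solutions tend to
$\delta_{(0,e)}$ as $n\to\infty$, uniformly in $t$. A diagonal argument
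gives solutions with $\mu_t=\delta_{(0,e)}$ for all $t$, whereas
$\Phi_t$ moves this point. So \eqref{eq:transport} fails for some data.
\end{remark}

\section{The tunnelling law}\label{sec:zener}

In this section we use the variable $y=x/\eps$. Let $G(y,y';z)$ be the
Green function of $H_0+U(\eps y)$. For a bounded set $I$ and $\IM z>0$,
put
\[
 D_I(z)=\int_I\IM G\Big(\frac x\eps,\frac x\eps;z\Big)dx
 =\eps\Tr\big(\1_I\IM(H^\eps-z)^{-1}\1_I\big).
\]
If $z=E+ir$ and $g=G(\cdot,y;z)$, then
\begin{equation}\label{eq:ward}
 \IM g(y)=r\|g\|^2,\qquad\|g\|\ge c>0 .
\end{equation}
The lower bound holds for bounded $z$ and $\eps y$, because $g'$ has a
unit jump at $y$ and $|g''|\le C|g|$ on either side of it. The same
facts hold for $G_0$.

\subsection{A Wegner estimate produced by the force}

\begin{lemma}\label{lem:compare}
Let $x=\eps y$ and $E$ be bounded, $\sqrt\eps\le r\le1$, and $z=E+ir$.
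Put $g=G(\cdot,y;z)$ and $g_0=G_0(\cdot,y;z-U(x))$. Then
\[
 \|g-g_0\|\le C\eps r^{-2}\|g_0\| .
\]
\end{lemma}

\begin{proof}
The function $g_0$ decays exponentially. On each side of $y$ we have
$|g_0''|\le C|g_0|$, so $\|g_0'\|\le C\|g_0\|$. Let $X=\cdot-y$ and
$z'=z-U(x)$. Then
\[
 (H_0-z')Xg_0=-2g_0',\qquad(H_0-z')X^2g_0=2g_0-4(Xg_0)' .
\]
Since $(H_0-z')^{-1}$ maps $L^2$ to $H^1$ with norm at most $C/r$, we
get $\|Xg_0\|_{H^1}\le Cr^{-1}\|g_0\|$ and
$\|X^2g_0\|\le Cr^{-2}\|g_0\|$. Finally,
\[
 g-g_0=-(H_0+U(\eps\,\cdot)-z)^{-1}\big(U(\eps\,\cdot)-U(x)\big)g_0,
\]
and $|U(\eps\,\cdot)-U(x)|\le C(\eps|X|+\eps^2X^2)$.
\end{proof}

\begin{proposition}\label{prop:wegner}
Let $U'\ne0$ on a compact interval $I$, and let $E_0\in\R$. Then
$\E D_I(E_0+ir)\le C$ for $\sqrt\eps\le r\le1$. For subintervals
$I'\subset I$,
\[
 \limsup_{\eps\to0}\E D_{I'}(E_0+i\sqrt\eps)
 \le C\int_{E_0-U(I')}dN ,
\]
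and the right hand side tends to zero with the length of $I'$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:compare} and \eqref{eq:ward},
$\IM G(y,y;z)\le C\IM G_0(y,y;z-U(x))$. Take expectations, use (K1), and
change variables to $\lambda=E_0-U(x)$. This gives
\[
 \E D_{I'}(E_0+ir)\le C\int_{E_0-U(I')}
 \int\frac{r\,dN(s)}{(s-\lambda)^2+r^2}\,d\lambda .
\]
Both claims follow, since $N$ is continuous and
$N(s)\le C\langle s\rangle^{1/2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:zener}}
The proof is a quantitative form of the argument of Thouless \cite{Th}.
Write $I=[x_1,x_2]$, $y_j=x_j/\eps$, $\eta=\eta_\eps$, and
$\mathsf g(z)=G(y_1,y_2;z)$. The Green function is a product of the two
Weyl solutions. For $y<y_1$ and $y'>y_2$ we therefore have
\[
 G(y',y)=\frac{G(y',y_2)}{G(y_2,y_2)}\;\mathsf g\;
 \frac{G(y_1,y)}{G(y_1,y_1)} .
\]
At $z=E+i\eta$, each quotient has $L^2$ norm between $c$ and $C/\eta$ on
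its half-line. The lower bound holds because the quotient solves the
equation and equals one at the end point. The upper bound follows from
\eqref{eq:ward}. Since $\eps\ln\eta\to0$, it suffices to find the limit
of $\eps\ln|\mathsf g(E+i\eta)|$. The case of $E-i\eta$ follows by
complex conjugation.

\emph{Step 1: away from the real axis.} Fix $\delta\in(0,1)$ and let
$z=E+i\delta$. Let $m_+^\eps$ be the analogue of $m_+$ for
$H_0+U(\eps y)$. Then
\[
 \ln|\mathsf g(z)|=\ln|G(y_1,y_1;z)|
 +\int_{y_1}^{y_2}\RE m_+^\eps(y,z)\,dy .
\]
In Lemma~\ref{lem:compare}, $\|g_0\|\le C_\delta$ and
$\|g-g_0\|=O(\eps)$. On $[y,y+1]$ these functions solve equations whose
coefficients differ by $O(\eps)$, so they are $O(\eps)$-close in $C^1$.
Moreover $|g_0(y)|\ge c\delta$ by \eqref{eq:ward}. It follows that
$\ln|G(y_1,y_1;z)|$ is bounded, and that
$m_+^\eps(y,z)=m_+(y,z-U(\eps y))+O(\eps)$. By Lemma~\ref{lem:avg} and
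(K1), almost surely and uniformly for $|E-E_0|\le R\sqrt\eps$,
\begin{equation}\label{eq:far}
 \eps\ln|\mathsf g(E+i\delta)|\longrightarrow
 -\int_IL(E_0-U(x)+i\delta)\,dx .
\end{equation}

\emph{Step 2: approaching the real axis.} We have
$\d_z\mathsf g=\int G(y_1,y)G(y,y_2)\,dy$. For $y_1<y<y_2$, the
integrand equals $\mathsf g\,G(y,y)$. For $y<y_1$, it equals
$\mathsf g\,G(y,y_1)^2/G(y_1,y_1)$. By \eqref{eq:ward}, this half-line
contributes at most $|\mathsf g|/\IM z$ in modulus, and so does the
half-line $y>y_2$. Hence
\[
 \big|\eps\,\d_r\ln|\mathsf g(E+ir)|+D_I(E+ir)\big|\le2\eps/r ,
\]
and therefore
\begin{equation}\label{eq:descend}
 \eps\Big|\ln\frac{|\mathsf g(E+i\eta)|}{|\mathsf g(E+i\delta)|}\Big|
 \le\int_\eta^\delta D_I(E+ir)\,dr+2\eps\ln\frac1\eta .
\end{equation}
The function $D_I$ is the Poisson integral of a positive measure. So
$rD_I(E+ir)$ increases with $r$, and
$D_I(E+ir)\le2(1+R^2)D_I(E_0+ir)$ whenever $|E-E_0|\le Rr$. Uniformly
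for $|E-E_0|\le R\sqrt\eps$, the integral in \eqref{eq:descend} is thus
at most
\[
 2(1+R^2)\Big(\int_{\sqrt\eps}^\delta D_I(E_0+ir)\,dr
 +\sqrt\eps\,\ln\frac1\eta\;D_I(E_0+i\sqrt\eps)\Big).
\]
By Proposition~\ref{prop:wegner}, its expectation is at most
$C_R(\delta+\sqrt\eps\ln(1/\eta))$. We combine this with
\eqref{eq:far} and Markov's inequality, and let first $\eps\to0$ and
then $\delta\to0$. In the last step we use (K1) and monotone
convergence. \qed

\section{Wave packets beyond Ehrenfest time}\label{sec:wp}

\subsection{The basic example}\label{sec:example}
Let $\varphi^\eps$ be the function \eqref{eq:example}, and write
$\chi=\chi_{\sigma_0}(\cdot,\lambda_0)$. The functions
$|\chi|^2=\kappa^{-1}$ and $|\chi'|^2=|m|^2\kappa^{-1}$ are stationary.
They are integrable, by (K2) or Lemma~\ref{lem:bloch}, and because
$\int_0^1|\chi'|^2\le C\int_0^1|\chi|^2$. By the mean ergodic theorem,
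$\|\varphi^\eps\|^2\to\|u_0\|^2\,\E\kappa^{-1}$ in probability. Next,
\[
 (H_0^\eps-\lambda_0)\varphi^\eps
 =-\eps^{-1/4}\big(2\sqrt\eps\,u_0'\chi'+\eps u_0''\chi\big).
\]
So the squares of both norms in \eqref{eq:wp} have expectation
$O(\eps)$.

If $\lambda_0\in\B$, take $g\in C_c^\infty(\B)$ equal to one near
$\lambda_0$. Then $(1-g(H_0^\eps))\varphi^\eps=O(\sqrt\eps)$. The
envelope varies by $O(\sqrt\eps)$ on the scale of the medium, so
\eqref{eq:kernel} gives
$\Pi_{-\sigma_0}g(H_0^\eps)\varphi^\eps=O(\sqrt\eps)$. Thus the
normalization of $\varphi^\eps$ is a wave packet at $z_0$.

\subsection{Confinement}
Suppose that \eqref{eq:wp} is at most $A\ge1$. Let $\phi_0$ be a fixed
smooth cutoff, equal to one near $q_0$ and supported in a small interval
$I_0$. Put $f=\phi_0\psi_0^\eps$. For small $\eps$,
\begin{equation}\label{eq:f}
 \|\psi_0^\eps-f\|+\|(H^\eps-E_0)f\|\le CA\sqrt\eps,\qquad
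 \|f\|_{L^1}^2\le CA^2\sqrt\eps .
\end{equation}
The last bound is the Cauchy--Schwarz inequality with the weight
$1+(x-q_0)^2/\eps$. For $R\ge1$, let $g_R\in C_c^\infty(\R;[0,1])$ equal
one on $[-R,R]$ and vanish outside $[-2R,2R]$. Set
$g^\eps(E)=g_R((E-E_0)/\sqrt\eps)$. Then
\begin{equation}\label{eq:window}
 \|\psi_0^\eps-g^\eps(H^\eps)f\|\le CA(R^{-1}+\sqrt\eps).
\end{equation}

\begin{proposition}\label{prop:confine}
Let $x_-\le q_0\le x_+$. Suppose that, at the energy $E_0$, the left
side of $x_-$ and the right side of $x_+$ are blocked. Then, for every
$\delta>0$, in probability,
\[
 \sup_{|t|\le T_\eps}\int_{x\notin[x_--\delta,\,x_++\delta]}
 |\psi^\eps(t,x)|^2dx\longrightarrow0 .
\]
\end{proposition}

\begin{proof}
Choose $[x_1,x_2]\subset(x_+,x_++\delta)$ with $U'\ne0$ on it and
$\int_{x_1}^{x_2}L(E_0-U)\,dx>0$. Take $I_0$ to the left of $x_1$. For
$|t|\le T_\eps$, the function $F(E)=e^{-itE/\eps}g^\eps(E)$ is bounded
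by one and has Lipschitz constant at most $CT_\eps/\eps$. Let
$\eta=\eps^2/T_\eps$. The convolution of $F$ with the Poisson kernel of
width $\eta$ is then uniformly $o(1)$-close to $F$. Hence, in operator
norm and uniformly in $t$,
\[
 F(H^\eps)=\frac1\pi\int F(E)\IM(H^\eps-E-i\eta)^{-1}dE+o(1).
\]
By Theorem~\ref{th:zener},
$\sup_{|t|\le T_\eps}\|\1_{x>x_2}F(H^\eps)\1_{x<x_1}\|\to0$ in
probability. Now use \eqref{eq:window}, and let $R\to\infty$ and then
$A\to\infty$. The left side is handled in the same way, by taking
adjoints in Theorem~\ref{th:zener}.
\end{proof}

If $\lambda_0\in\F$, both sides of $q_0$ are blocked, by
\S\ref{sec:frozen}. So Theorem~\ref{th:wp}(a) follows with $x_\pm=q_0$.
In case (c), the proposition applies with $x_\pm$ the turning points of
the orbit.

\subsection{Bloch oscillations}

\begin{proof}[End of the proof of Theorem~\ref{th:wp}]
Let $\lambda_0$ lie in the band $B$, with $E_0\notin\Crit$. We first
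bound the time spent in a bounded set $I$. We have
\[
 g^\eps(s)^2\le(1+4R^2)\sqrt\eps\,\IM(s-E_0-i\sqrt\eps)^{-1}.
\]
So Lemma~\ref{lem:time}, \eqref{eq:f} and \eqref{eq:window} give, for
small $\eps$ and \emph{all} $t_0\in\R$,
\begin{equation}\label{eq:sojourn}
 \int_{t_0}^{t_0+1}\|\1_I\psi^\eps(t)\|^2dt
 \le CA^2\big(R^2D_I(E_0+i\sqrt\eps)+R^{-2}+\eps\big).
\end{equation}

Suppose that (b) or (c) fails. Then, along a sequence $\eps_n\to0$, the
quantity in question exceeds a fixed positive number on events
$\mathcal A_n$ of probability at least some $\alpha>0$.

Enumerate the points where $E_0-U$ is an edge of $B$. At each of them,
$U'\ne0$. By Proposition~\ref{prop:wegner}, the first $l$ of these
points have a neighborhood $I_l$ such that
\[
 \limsup_{\eps\to0}\E D_{I_l}(E_0+i\sqrt\eps)<\alpha\,4^{-l-1}.
\]
Using Markov's inequality, we can find $A$, sequences $l_n\to\infty$ and
$\delta_n\to0$, and events $\mathcal G_n$ of probability at least
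$1-\alpha/2$ for large $n$, on which the following hold with
$\eps=\eps_n$:
\begin{itemize}
\item \eqref{eq:wp} is at most $A$, and
$\|\Pi_{-\sigma_0}\psi_0^\eps\|\le\delta_n$;
\item $D_{I_l}(E_0+i\sqrt\eps)\le2^{-l}$ for all $l\le l_n$;
\item in case (c), the mass outside $[x_--\delta_n,x_++\delta_n]$ is at
most $\delta_n$ for all $|t|\le T_\eps$.
\end{itemize}
By Fatou's lemma, some $\omega\in\Omega_0$ belongs to infinitely many of
the events $\mathcal A_n\cap\mathcal G_n$. We fix this $\omega$ and keep
only those $n$.

Let $t_n$ be arbitrary times. After extraction, the solutions
$\psi^{\eps_n}(t_n+t)$ have Wigner measures $\mu_t$. By \eqref{eq:f} and
Lemma~\ref{lem:energy}, each $\mu_t$ is carried by $\{E=E_0\}$, and its
$x$-marginal is the vague limit of the position densities. In
\eqref{eq:sojourn} with $I=I_l$, let $n\to\infty$, then $l\to\infty$,
then $R\to\infty$. We find that, for a.e.\ $t$, the measure $\mu_t$
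gives no mass to $\{\lambda\in\d B\}$. Proposition~\ref{prop:reflect}
yields
\[
 \mu_t^B=(\Phi_t)_*\mu_0^B\qquad\text{for all }t .
\]

In case (b), take $t_n=0$. Then $\mu_0=\delta_{z_0}$, so
$\mu_t=\delta_{\Phi_t(z_0)}$. The convergence is locally uniform in $t$
by Lemma~\ref{lem:wigner}. This contradicts $\omega\in\mathcal A_n$.

In case (c), choose $|t_n|\le T_{\eps_n}$ at which the difference in (c)
is bounded away from zero. Then $\mu_0$ is a probability measure on
$\{E=E_0,\ x_-\le x\le x_+\}$, which is the orbit of $z_0$. Every point
of this orbit has the same time average over one period. Hence
\[
 \int_{t_n}^{t_n+\tau}\!\!\int\phi\,|\psi^{\eps_n}|^2dx\,ds
 \longrightarrow\int_0^\tau\!\!\int\phi\,d(\Phi_s)_*\mu_0\,ds
 =\int_0^\tau\phi(q(s))\,ds ,
\]
which is again a contradiction.
\end{proof}

\end{document}
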